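\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\pagestyle{plain}
\title{The Falconer Distance Problem over Non-Archimedean Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a non-degenerate quadratic form in $d\ge 2$ variables over a
non-Archimedean local field $K$ of characteristic $\ne 2$. It is proved that
$\{Q(x-y):\ x,y\in E\}$ has positive Haar measure for every Borel set
$E\subset K^d$ of Hausdorff dimension greater than $\lceil d/2\rceil$. This
bound is optimal for all forms if $d$ is even, and for forms of maximal Witt
index if $d$ is odd. In particular, it is optimal in every dimension for the
sum of squares over $\mathbb Q_p$, $p\ne 2$. For split forms in positive
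characteristic, the threshold for the existence of an interior point is shown
to be $(d+1)/2$.
\end{abstract}

\bigskip
{\bf Key words: }\ local field, distance set, Hausdorff dimension, quadratic
form, spherical average

{\bf MSC 2020}. Primary: 28A78; 11S80. Secondary: 43A25; 11E08.

\section{INTRODUCTION}

Falconer \cite{F} proved that the distances between points of a compact set
$E\subset \mathbb R^d$ fill a set of positive measure if $\dim E>(d+1)/2$, and
that the exponent cannot be taken below $d/2$. After a long series of partial
results (see \cite{M,KS,GIOW,DIOWZ,Liu} and references therein), the
conjectured exponent $d/2$ was obtained recently by OpenAI \cite{OA}; see also
\cite{BIY,ILLLR}.

The same question makes sense over a non-Archimedean local field $K$. For a
non-degenerate quadratic form $Q$ on $K^d$, the basic example being the sum of
squares on $\mathbb Q_p^d$, set
$$
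D_Q(E)=\{ Q(x-y):\ x,y\in E\} .
$$
One asks for the least number $s(Q)$ such that $D_Q(E)$ has positive Haar
measure for every Borel set $E\subset K^d$ with $\dim E>s(Q)$. The counterpart
of this problem over finite fields has been studied intensively
\cite{IR,HIKR,PSTX}. For the rings $\mathbb Z/p^r\mathbb Z$, there are results
in terms of the density of a set \cite{Li,PX}. Over $K$ itself, Falconer's
argument gives $s(Q)\le (d+1)/2$, and we know of no better bound in the
literature. Two features have no analog in the Euclidean problem. Every form in
five or more variables is isotropic, and $K$ may contain closed subfields of
finite index. Because of the latter, the sharp Furstenberg set and projection
estimates, proved for $\mathbb Q_p$ by Shen \cite{Sh}, fail over all the other
non-Archimedean local fields.

In this paper we prove (Theorems 1 and 2) that for any $K$ of characteristic
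$\ne 2$,
\begin{equation}\label{main}
s(Q)=\begin{cases}
d/2, & \text{if $d$ is even;}\\
(d+1)/2, & \text{if $d$ is odd and $Q$ has Witt index $(d-1)/2$.}
\end{cases}
\end{equation}
If the residue characteristic is odd, this solves the problem for the sum of
squares in every dimension. One class of forms is not covered by
(\ref{main}), namely those with $d$ odd and Witt index $(d-3)/2$. For them we
obtain only $d/2\le s(Q)\le (d+1)/2$.

Thus subfields do not affect the exponents (\ref{main}). On the other hand,
they provide obstructions to the existence of interior points in $D_Q(E)$. If
$K$ has a closed subfield of index 2, which is always so in positive
characteristic, and $Q$ has Witt index $d/2$, then the Mattila-Sj\"olin
exponent $(d+1)/2$ (see \cite{MS}) cannot be lowered (Theorem 3). In this case
the thresholds for measure and for interior are different.

The architecture of the proof of the upper bound is that of \cite{OA}. One
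estimates simultaneously a count of almost equal distances and a spherical
Fourier energy. Directions are subjected to tube and projection tests, each
kept until the recursion reaches its scale, and the losses are paid by two
values of a mass profile. The link between distances and spherical energies is
due to Mattila \cite{M}. Profiles and the linearization over an interval of
scales were used by Keleti and Shmerkin \cite{KS}, and related inductions
appear in \cite{GSW,Liu}. Our estimate of radial projections follows Orponen
\cite{O}, with the reduction of dimension from \cite{DIOWZ}. We carry out this
scheme inside a cone of non-isotropic directions, so that the Witt index plays
no role. There an average of plane waves can be computed exactly, and tubes are
cosets of subgroups. No result about Euclidean distances and no sum-product
theorem is used, and all the estimates are proved below.

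\section{Preliminaries}

{\bf 2.1. Local fields and measures.} Throughout the paper, $d\ge 2$, and $K$
is a non-Archimedean local field of characteristic $\ne 2$, with the ring of
integers $O$, a prime element $\varpi$, and $q$ residue classes. The absolute
value is normalized by $|\varpi |=q^{-1}$, and $O$ has Haar measure 1. We fix
an additive character $\chi$ trivial on $O$ but not on $\varpi^{-1}O$; see
\cite{T}. Balls are closed, and their radii are integer powers of $q$. The
Hausdorff dimension is taken with respect to $\|x\|=\max |x_l|$. Facts about
quadratic forms can be found in \cite{Lam}.

We use Frostman's lemma in the following form \cite{H}. If $E\subset K^d$ is a
Borel set and $\dim E>s$, then there is a probability measure $\mu$ on a
compact subset of $E$, such that every ball of radius $\delta$ has measure
$\le C\delta^s$. We call such $\mu$ an {\it $s$-measure}. Conversely, a set
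carrying an $s$-measure has dimension $\ge s$.

For a finite positive measure $\lambda$ on $K$, let
$\widehat\lambda (r)=\int \chi (rt)\,d\lambda (t)$. The integral of $\chi (rt)$
over $|r|\le R$ equals $R$ if $|t|\le 1/R$, and vanishes otherwise. Hence
\begin{equation}\label{energy}
\int\limits_{|r|\le R}|\widehat\lambda (r)|^2\,dr=R\sum_I\lambda (I)^2,
\end{equation}
where $I$ runs over the balls of radius $1/R$.

\medskip
{\bf 2.2. Polar coordinates.} Until Section 5 we assume that
\begin{equation}\label{normal}
Q(z)=z_1^2+Q'(z'),\qquad Q'(z')=\sum_{l=2}^dc_lz_l^2,\qquad
0\ne c_l\in 4\varpi O,
\end{equation}
where $z=(z_1,z')$. Let $B$ be the symmetric bilinear form with $B(z,z)=Q(z)$.
For $u\in O^{d-1}$, the binomial series defines
$\sqrt{1\pm Q'(u)}\in 1+2\varpi O$, as a power series in $u$ whose non-constant
coefficients belong to $2\varpi O$. Let
$$
\Omega =\left\{ \omega =\left( \sqrt{1-Q'(u)},u\right) :\ u\in O^{d-1}\right\} .
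$$
This is a compact open part of the quadric $Q=1$. The map $\omega \mapsto u$ is
an isometry onto $O^{d-1}$, and we set $d\omega =du$. Balls in $\Omega$ are
called {\it caps}.

Every point of the cone $\Gamma =\{ z\ne 0:\ \|z'\|\le |z_1|\}$ is written
uniquely as $z=\rho (z)\omega (z)$ with $\omega (z)\in \Omega$. Here
$$
\rho (z)=z_1\sqrt{1+Q'(z'/z_1)},\qquad \rho (z)^2=Q(z),\qquad |\rho (z)|=\|z\|,
$$
and $\omega (-z)=\omega (z)$. In the coordinates $\xi =r\omega$ we have
$d\xi =|r|^{d-1}dr\,d\omega$. If $z\in \Gamma$ and $\|v\|<\|z\|$, then
$z+v\in \Gamma$, and $\rho (z+v)/z_1$, $\omega (z+v)$ are power series in
$v/z_1$ with coefficients in $O$. Therefore
\begin{equation}\label{taylor}
\|\omega (z+v)-\omega (z)\|\le \frac{\|v\|}{\|z\|},\qquad
|\rho (z+v)-\rho (z)-B(v,\omega (z))|\le \frac{\|v\|^2}{\|z\|}.
\end{equation}

The deviation of a vector $z$ from the direction $\omega$ is measured by
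$z\wedge \omega =z'-z_1\omega'/\omega_1$. Since
$\omega \mapsto \omega'/\omega_1$ is an isometry,
\begin{equation}\label{wedge}
\|z\wedge \omega \|=\begin{cases}
\|z\|\cdot \|\omega -\omega (z)\|, & \text{if $z\in \Gamma$;}\\
\|z\|, & \text{if $z\notin \Gamma$.}\end{cases}
\end{equation}

For a finite positive measure $\nu$ on $K^d$ we write
$\widehat\nu (\xi )=\int \chi (B(x,\xi ))\,d\nu (x)$. Then
$r\mapsto \widehat\nu (r\omega )$ is the Fourier transform of the image of
$\nu$ under $x\mapsto B(x,\omega )$. This is the relation between the Fourier
and Radon transforms; see \cite[Sect.~2.4]{K}. The substitution
$\xi_l\mapsto c_l\xi_l$ and the $d$-dimensional version of (\ref{energy}) give
\begin{equation}\label{planch}
\int\limits_{\|\xi \|\le R}|\widehat\nu (\xi )|^2\,d\xi \le
C_QR^d\sum_P\nu (P)^2,
\end{equation}
where $P$ runs over the balls of radius $1/R$.

\medskip
{\bf 2.3. Averages of plane waves.} We need the following exact form of the
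stationary phase method.

\begin{lem}
There are constants $A,A_1$ depending only on $K$ and $Q$, for which the
following is true for all $r\ne 0$, $z\ne 0$.

{\rm (i)} If $\theta$ is a cap of radius $\delta \le 1$, and
$\|z\wedge \omega \|>A\max \left( \|z\|\delta ,(|r|\delta )^{-1}\right)$ for
some $\omega \in \theta$, then $\int_\theta \chi (rB(z,\omega ))\,d\omega =0$.

{\rm (ii)} If a function $m$ is constant on caps of radius $\delta \le 1$, and
$|r|\cdot \|z\|\delta^2\ge A_1$, then
$$
\int\limits_\Omega m(\omega )\chi (rB(z,\omega ))\,d\omega =\begin{cases}
\gamma (r\rho (z))\chi (r\rho (z))m(\omega (z)), & \text{if $z\in \Gamma$;}\\
0, & \text{if $z\notin \Gamma$.}\end{cases}
$$
Here $\gamma$ is a fixed function, $\gamma (u^2t)=\gamma (t)$ for $|u|=1$, and
$|\gamma (t)|=c|t|^{-(d-1)/2}$ for $|t|\ge A_1$, with a constant $c>0$.
\end{lem}

{\it Proof}. (i) The phase $\varphi (u)=B(z,\omega )$ is a power series with
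coefficients bounded by $\|z\|$, and
$\partial \varphi /\partial u_l=c_l(z\wedge \omega )_l$. Take
$A=\max |c_l|^{-1}$. At the given point, some partial derivative has an
absolute value $D>\max (\|z\|\delta ,(|r|\delta )^{-1})$. As a function of the
corresponding coordinate, $\varphi$ multiplies all distances in $\theta$
exactly by $D$. Thus it maps a ball of radius $\delta$ onto a ball of radius
$D\delta >|r|^{-1}$, multiplying the Haar measure by a constant. The integral
of $\chi (rt)$ over the latter ball is zero.

(ii) Let $\delta_0$ be the least power of $q$ with
$\delta_0^2\ge (|r|\cdot \|z\|)^{-1}$. If $A_1$ is large, then
$A\delta_0/\delta$ is as small as we wish. By (i), a cap of radius $\delta_0$
can contribute only if $\|z\wedge \omega \|\le A\|z\|\delta_0$ on it. By
(\ref{wedge}), this settles the case $z\notin \Gamma$. For $z\in \Gamma$, the
integral equals $m(\omega (z))\int_U\chi (rB(z,\omega ))\,d\omega$, where $U$
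is any union of caps of radius $\delta_0$ containing the
$A\delta_0$-neighbourhood of $\omega (z)$ in $\Omega$.

Let $e_1=(1,0,\ldots ,0)$ and $p=e_1+\omega (z)$, so that $|Q(p)|=|4|$. The
involution $\sigma v=2B(v,p)p/Q(p)-v$ preserves $Q$, sends $e_1$ to
$\omega (z)$, and has norm $\le |2|^{-1}$. It preserves the invariant measure
of the quadric, which equals $du/|2\omega_1|=d\omega /|2|$ on $\Omega$. Hence
we may take $U=\sigma U_0$, where $U_0$ is the cap around $e_1$ of a fixed
small radius $\varepsilon_0$. The integral over $U$ becomes
$\int_{U_0}\chi (t\omega_1)\,d\omega$ with $t=r\rho (z)$. The substitution
$v=u\sqrt{2/(1+\omega_1)}$ is an isometry of the ball $\|u\|\le \varepsilon_0$,
and $\omega_1=1-Q'(v)/2$. We obtain the required formula with
$$
\gamma (t)=\int\limits_{\|v\|\le \varepsilon_0}\chi (-tQ'(v)/2)\,dv.
$$
The invariance of $\gamma$ is obvious. Expanding the square of this Gaussian
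integral we find that $|\gamma (t)|^2=\prod_l|c_lt|^{-1}$ for large $|t|$.
$\qquad \blacksquare$

\medskip
{\bf 2.4. Radial projections.} Let $k\ge 1$ be an integer, and let
$\mu_1,\mu_2$ be $s$-measures on $O^d$ with $s>k$. Suppose that
$x-y\in \Gamma$ and $\|x-y\|=1$ for all $x\in \supp \mu_1$,
$y\in \supp \mu_2$. For $\delta \le 1$, denote
$$
\Theta_\delta (x,y)=\delta^{-k}\mu_2\{ y':\ \|\omega (x-y')-\omega (x-y)\|\le
\delta \} .
$$

\begin{lem}
There is $\varkappa >0$, such that
$\sup_\delta \iint \Theta_\delta^\varkappa \,d\mu_1\,d\mu_2<\infty$.
\end{lem}

{\it Proof}. Let $W$ be a Haar distributed $k\times d$ matrix over $O$. For
$z\ne 0$, the vector $Wz$ is uniformly distributed in the ball
$\{\|t\|\le \|z\|\}$ of $K^k$. For $t\in O^k$ and $l\ge 0$ put
$$
\Phi_l(W,t)=q^{lk}\mu_2\{ y:\ \|Wy-t\|\le q^{-l}\} ,
$$
and define $\Psi_l$ in the same way from $\mu_1$. With norms taken in $(W,t)$,
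$$
\|\Phi_l\|_2^2=\iint \min \left( q^{lk},\|y-y'\|^{-k}\right)
d\mu_2(y)\,d\mu_2(y').
$$
Since $\Phi_{l-1}$ is a conditional expectation of $\Phi_l$, we get
$\|\Phi_l-\Phi_{l-1}\|_2^2\le Cq^{-l(s-k)}$. Also
$\|\Phi_l-\Phi_{l-1}\|_\infty \le q^{lk}$. Therefore the sequence $\Phi_l$ is
bounded in $L_{2+2\varkappa}$ if $2\varkappa k<s-k$. The same is true for
$\Psi_l$.

Let $\delta =q^{-l}$. The event $\|W(x-y)\|\le \delta$ has probability
$\delta^k$. On this event $\|W(x-y')\|\le \delta$ for all $y'\in \supp \mu_2$
counted in $\Theta_\delta (x,y)$, so that
$\Theta_\delta (x,y)\le \Phi_l(W,Wx)$. Averaging over this event and then
integrating in $y$ we find that
\begin{multline*}
\iint \Theta_\delta^\varkappa \,d\mu_1\,d\mu_2\le
\iint \Phi_l(W,Wx)^{1+\varkappa}\,d\mu_1(x)\,dW\\
=\iint \Phi_l^{1+\varkappa}\Psi_l\,dt\,dW\le
\|\Phi_l\|_{2+2\varkappa}^{1+\varkappa}\|\Psi_l\|_2.\qquad \blacksquare
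\end{multline*}

\section{Profiles and Tests}

{\bf 3.1. Scales.} In Sections 3 and 4 we fix integers $M\ge 5$ and $N$, and
set $\Lambda =q^T$. The integer $T$ is assumed to be sufficiently large in
terms of $K,Q,M,N$. We write $X\lesssim Y$ if $X\le \Lambda^CY$, where $C$
{\it depends only on $d$}. Note that this notation absorbs fixed powers of $T$
and all constants depending on $K,Q,M,N$.

A {\it $b$-cube} is a ball of radius $\Lambda^{-b}$ in $O^d$. The $b$-cube
containing $x$ is denoted by $P_b(x)$, and $x_P$ denotes a point of a cube $P$.
A {\it $j$-cap} is a cap of radius $\Lambda^{-j}$. A vector $z$ has {\it level}
$i$ if $\Lambda^{-i-1}<\|z\|\le \Lambda^{-i}$. For $i<b$, an
{\it $(i,b,\omega )$-tube} is a coset in $O^d$ of the group
$$
\{ z:\ \|z\|\le \Lambda^{-i},\ \|z\wedge \omega \|\le \Lambda^{-b}\} .
$$
It is a union of $b$-cubes. Let
$Z_n=\{ r\in K:\ \Lambda^{n-1}<|r|\le \Lambda^n\}$, and let
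$\mathcal E_n(\lambda )$ be the quantity (\ref{energy}) with $R=\Lambda^n$. By
(\ref{energy}), $\mathcal E_n$ is monotone on positive measures, and
$\mathcal E_n(\lambda )\le \Lambda \mathcal E_{n-1}(\lambda )$.

A {\it profile} is a real sequence $g(0)=0,g(1),\ldots ,g(N)$ with
$|g(b+1)-g(b)|\le d$. Given a profile and a probability measure $\mu$ on $O^d$,
we put
$$
m_b=\Lambda^{-db/2-g(b)},\qquad h(a,b)=\min_{a\le i\le b}g(i),
$$
$$
X_n=\{ x\in O^d:\ m_b/q<\mu (P_b(x))\le m_b\ \text{ for all }b\le n\} .
$$
The set $X_n$ is a union of $n$-cubes, and it decreases as $n$ grows.

The {\it lowest point} of an interval of integers is the leftmost point where
$g$ attains its minimum on this interval. Let $R(b)$ be the largest integer
$R\in [0,N]$, such that $b$ is the lowest point of $[b-R,b+R]\cap [0,N]$.
Clearly,
\begin{gather}
g(b)=h(a,b),\quad \text{if }0\le b-a\le R(b);\label{R1}\\
\min (R(b),R(b'))<|b-b'|,\quad \text{if }b\ne b';\label{R2}\\
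R(b)\ge \min (b-u,v-b),\quad \text{if $b$ is the lowest point of $[u,v]$.}
\label{R3}
\end{gather}

\medskip
{\bf 3.2. Tests.} Let $P\subset X_b$ be a $b$-cube, $\omega \in \Omega$, and
$1\le j\le N-b$. We say that $(P,\omega )$ {\it passes the test $(b,j)$}, if
the following two conditions hold.

(T1) If $j\le b$, then the number of $b$-cubes $P'\subset X_b$, for which
$z=x_P-x_{P'}$ has level $b-j$ and $\|z\wedge \omega \|\le \Lambda^{-b}$, is at
most $\Lambda^{d+2+g(b)-g(b-j)}$.

(T2) For the restriction $\nu$ of $\mu$ to $P\cap X_{b+j}$,
$$
\int\limits_{Z_{b+j}}|\widehat\nu (r\omega )|^2\,dr\le
\Lambda^{d+2+b+g(b)-g(b+j)}m_b^2.
$$

\begin{lem}
For a given $P$, the result of the test $(b,j)$ depends only on the $j$-cap
containing $\omega$. The test fails on at most $\Lambda^{dj/2-2}$ such caps.
\end{lem}

{\it Proof}. The first assertion follows from (\ref{wedge}) for (T1). For (T2)
it follows from the inequality
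$|rB(x-x_P,\omega -\widetilde\omega )|\le 1$, valid for $x\in P$,
$r\in Z_{b+j}$, $\|\omega -\widetilde\omega \|\le \Lambda^{-j}$.

The $(b-j)$-cube containing $P$ contains at most
$qm_{b-j}/m_b=q\Lambda^{dj/2+g(b)-g(b-j)}$ of the $b$-cubes of $X_b$. By
(\ref{wedge}), each of them is counted in (T1) only for $\omega$ from one
$(j-1)$-cap, that is for at most $\Lambda^{d-1}$ of the $j$-caps. Thus (T1)
fails on at most $q\Lambda^{dj/2-3}$ caps.

By polar coordinates and (\ref{planch}), the sum of the integrals in (T2) over
all $j$-caps does not exceed
$$
\Lambda^{(d-1)j}\Lambda^{-(d-1)(b+j-1)}C_Q\Lambda^{d(b+j)}m_bm_{b+j}
=C_Q\Lambda^{d-1+b+dj/2+g(b)-g(b+j)}m_b^2.
$$
Thus (T2) fails on at most $C_Q\Lambda^{dj/2-3}$ caps. $\qquad \blacksquare$

\medskip
The tests will be used through two consequences. Suppose first that
$(P,\omega )$ passes the tests $(b,j)$ for $j\le b-i$, and let $\tau$ be the
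$(i,b,\omega )$-tube containing $P$. Summing (T1) over $j$ we get
\begin{equation}\label{tube}
\# \{ \text{$b$-cubes in }\tau \cap X_b\} \lesssim \Lambda^{g(b)-h(i,b)}.
\end{equation}
Next, let $b\le n\le N$, and suppose that $(P,\omega )$ passes the tests
$(b,j)$ for $j\le n-b-2$. Denote by $\nu_l$ the image of $\mu |_{P\cap X_l}$
under $x\mapsto B(x,\omega )$. Then
\begin{equation}\label{proj}
\mathcal E_n(\nu_n)\lesssim \Lambda^{b+g(b)-h(b,n)}\mu (P)^2.
\end{equation}
Indeed, $\mathcal E_b(\nu_b)\le \Lambda^bm_b^2$. Since $\nu_l\le \nu_{l-1}$,
the difference $\mathcal E_l(\nu_l)-\mathcal E_{l-1}(\nu_{l-1})$ is at most the
integral in (T2) with $j=l-b$. We use this for $l\le n-2$, and the last two
steps cost a factor $\Lambda^2$.

\medskip
{\bf 3.3. The energies.} For $0\le a\le n\le N$ and an integer $J$, put
$$
J_b=\min (R(b)+M,\ n-b-2,\ J),\qquad a<b\le n.
$$
Let $w_{a,n,J}(x,\omega )=1$ if $x\in X_n$ and $(P_b(x),\omega )$ passes all
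the tests $(b,j)$ with $a<b\le n$, $1\le j\le J_b$. Otherwise let
$w_{a,n,J}(x,\omega )=0$. This weight is constant on $J^*$-caps, where
$J^*=\max (0,\max_bJ_b)$; we call $J^*$ its {\it resolution}. The weight can
only grow if $a$ is increased, or if $n$ or $J$ is decreased. Moreover, for
$a\le b\le n$,
\begin{equation}\label{drop}
\text{on each $b$-cube, $w_{a,n,J}(\cdot ,\omega )$ equals either
$w_{b,n,J}(\cdot ,\omega )$ or $0$.}
\end{equation}

For a weight $w$ and a cube $P$, let
$$
f_P(r,\omega )=\int\limits_Pw(x,\omega )\chi (rB(x,\omega ))\,d\mu (x).
$$
Taking $w=w_{a,n,J}$ and summing over the $a$-cubes, we define the spherical
energy
$$
S_{a,n,J}(r)=\sum_P\int\limits_\Omega |f_P(r,\omega )|^2\,d\omega ,\qquad
F(a,n,J)=\Lambda^{(d-1)n}\int\limits_{Z_n}S_{a,n,J}(r)^2\,dr.
$$

For $i\le n$, let $J(i,n)=\lfloor (n-i)/2\rfloor -2$. Consider the pairs
$(x,y)$, such that $x-y\in \Gamma$ has level $i$, and the weight
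$w_{i,n,J(i,n)}$ equals 1 at both $(x,\omega (x-y))$ and $(y,\omega (x-y))$. We
call them {\it $(i,n)$-pairs}. Let $\lambda_{i,n}$ be the image, under
$(x,y)\mapsto \rho (x-y)$, of the restriction of $\mu \times \mu$ to the
$(i,n)$-pairs. The distance energy and its high frequency part are
$$
G(i,n)=\Lambda^{(d-1)i}\mathcal E_n(\lambda_{i,n}),\qquad
H(i,n)=\Lambda^{(d-1)i}\int\limits_{Z_n}|\widehat\lambda_{i,n}(r)|^2\,dr.
$$
Since $\lambda_{i,n}\le \lambda_{i,n-1}$, we have
\begin{equation}\label{lower}
G(i,n)\le G(i,n-1)+H(i,n),\qquad G(i,n)\le \Lambda G(i,n-1).
\end{equation}

\section{Estimates of the Energies}

{\bf 4.1. Four reductions.} The first two lemmas reduce the spherical energy
either to smaller cubes or to the distance energy. In both of them, $J^*$ is
the resolution of $w_{a,n,J}$.

\begin{lem}
If $a\le b\le n$, then $F(a,n,J)\le \Lambda^{2d(b-a)}F(b,n,J)$. If, in
addition, $a<b$ and
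\begin{equation}\label{jump}
g(b)=h(a,b),\quad b-a\le J_b,\quad 2(b-a)\le n-a-3,\quad J^*\le n-b-2,
\end{equation}
then $F(a,n,J)\lesssim F(b,n,J)$.
\end{lem}

{\it Proof}. The first assertion follows from the Cauchy-Schwarz inequality and
(\ref{drop}). To prove the second one, write, with $w=w_{a,n,J}$,
\begin{equation}\label{expand}
S_{a,n,J}(r)=\iint\limits_{\|x-y\|\le \Lambda^{-a}}\int\limits_\Omega
w(x,\omega )w(y,\omega )\chi (rB(x-y,\omega ))\,d\omega \,d\mu (x)\,d\mu (y).
\end{equation}
The weight is constant on caps of radius $\delta =\Lambda^{-(n-b-2)}$. For
$r\in Z_n$, both $\|x-y\|\delta$ and $(|r|\delta )^{-1}$ are at most
$\Lambda^{-b-1}$. The set where $\|(x-y)\wedge \omega \|>\Lambda^{-b}$ is a
union of such caps, and by Lemma 1(i) it contributes nothing. Therefore
$$
S_{a,n,J}(r)=\int\limits_\Omega \sum_\tau \Bigl| \sum_{P\subset \tau}
f_P(r,\omega )\Bigr|^2d\omega ,
$$
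where $\tau$ runs over the $(a,b,\omega )$-tubes, and $P$ runs over $b$-cubes.
If $f_P(r,\omega )\ne 0$, then $P\subset X_b$, and $(P,\omega )$ passes the
tests $(b,j)$, $j\le b-a$. By (\ref{tube}), each inner sum has $\lesssim 1$
nonzero terms. Now the Cauchy-Schwarz inequality and (\ref{drop}) give
$S_{a,n,J}\lesssim S_{b,n,J}$ on $Z_n$. $\qquad \blacksquare$

\begin{lem}
If $2J\ge n-a$ and $2J^*\le n-a-2M$, then
$$
F(a,n,J)\lesssim F(a+M,n,J)+\max_{a\le i<a+M}G(i,n).
$$
\end{lem}

{\it Proof}. By (\ref{drop}), the contribution to (\ref{expand}) of the pairs
with $\|x-y\|\le \Lambda^{-a-M}$ lies between 0 and $S_{a+M,n,J}(r)$. Consider
the pairs for which $x-y$ has level $i$, $a\le i<a+M$. For $r\in Z_n$ we have
$|r|\cdot \|x-y\|\Lambda^{-2J^*}\ge \Lambda$, so that Lemma 1(ii) applies. Only
the pairs with $x-y\in \Gamma$ remain.

Let us split them according to the class of $\rho (x-y)$ modulo squares of
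units. There are at most $C_KT$ classes. The class of an element $t$
contributes $\gamma (rt)\widehat\lambda (r)$, where $\lambda$ is a positive
measure, and $\lambda \le \lambda_{i,n}$ because
$w_{a,n,J}\le w_{i,n,J(i,n)}$. Since
$|\gamma (rt)|^2\lesssim \Lambda^{-(d-1)(n-i)}$, we get
$$
\Lambda^{(d-1)n}\int\limits_{Z_n}|\gamma (rt)\widehat\lambda (r)|^2\,dr
\lesssim \Lambda^{(d-1)i}\mathcal E_n(\lambda )\le G(i,n).
$$
It remains to use the triangle inequality in $L_2(Z_n)$. $\qquad \blacksquare$

\medskip
The next lemma leads back from distances to spherical energies. We need it for
two measures $\mu_1,\mu_2$ with profiles $g_1,g_2$, and mark the corresponding
objects by the index $\alpha =1,2$. Let $J=J(i,n)$ and $2\le b-i\le J$. Let
$w_1,w_2$ be weights, constant on $J$-caps, such that on each $b$-cube
$w_\alpha (\cdot ,\omega )$ equals either
$w^{(\alpha )}_{b,n,J}(\cdot ,\omega )$ or 0. Assume also that, whenever
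$w_1(x,\omega )=1$, the pair $(P_b(x),\omega )$ passes the tests $(b,j)$,
$j\le b-i$, for $\mu_1$ and $g_1$. Let $\lambda$ be the image under
$\rho (x-y)$ of the measure
$$
w_1(x,\omega (x-y))\,w_2(y,\omega (x-y))\,d\mu_1(x)\,d\mu_2(y)
$$
restricted to the pairs, for which $x-y\in \Gamma$ has level $i$.

\begin{lem}
Under these assumptions,
$$
\Lambda^{(d-1)i}\int\limits_{Z_n}|\widehat\lambda (r)|^2\,dr\lesssim
\Lambda^{g_1(b)-h_1(i,b)}\bigl( F_1(b,n,J)F_2(b,n,J)\bigr)^{1/2}.
$$
\end{lem}

{\it Proof}. We have $\lambda =\sum \lambda_{P,P'}$, where $\lambda_{P,P'}$ is
the contribution of $P\times P'$, and the sum is over the pairs of $b$-cubes
for which $z=x_P-x_{P'}\in \Gamma$ has level $i$. By (\ref{taylor}), on
$P\times P'$ we have $|\rho (x-y)-\rho (z)|\le \Lambda^{-b}$. In particular,
$\rho (x-y)/\rho (z)$ is within $\Lambda^{-1}$ of 1, so that it is the square
of a unit. The set
$\theta =\{ \omega :\ \|z\wedge \omega \|\le \Lambda^{-b}\}$ is a cap of radius
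$\ge \Lambda^{-J}$ containing all the directions $\omega (x-y)$. Lemma 1(ii),
with $m=1_\theta w_1(x,\cdot )w_2(y,\cdot )$, gives
\begin{equation}\label{pair}
\widehat\lambda_{P,P'}(r)=\gamma (r\rho (z))^{-1}\int\limits_\theta
f_P^{(1)}(r,\omega )\overline{f_{P'}^{(2)}(r,\omega )}\,d\omega ,\qquad
r\in Z_n.
\end{equation}

Let $I$ run over the balls of radius $\Lambda^{-b}$ in
$\{ |t|\le \Lambda^{-i}\}$, choose $t_I\in I$, and let
$\lambda_I=\lambda |_I$. If $\omega \in \theta$ and $\rho (z)\in I$, then $P$
and $P'$ lie in the same $(i,b,\omega )$-tube $\tau$, and by (\ref{wedge}),
$P'=P-t_I\omega$. Thus (\ref{pair}) implies
$$
|\widehat\lambda_I(r)|\lesssim \Lambda^{(d-1)(n-i)/2}\int\limits_\Omega
\sum_\tau \sum_{P\subset \tau}\bigl| f_P^{(1)}\bigr| \,
\bigl| f^{(2)}_{P-t_I\omega}\bigr| \,d\omega .
$$
For fixed $P$ and $\omega$, the cubes $P-t_I\omega \subset \tau$ are distinct.
By the Minkowski inequality and (\ref{tube}), the $\ell_2$-norm in $I$ of the
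sum over $P$ is at most
\begin{multline*}
\sum_{P\subset \tau}\bigl| f_P^{(1)}\bigr|
\Bigl( \sum_{P'\subset \tau}\bigl| f_{P'}^{(2)}\bigr|^2\Bigr)^{1/2}\\
\lesssim \Lambda^{(g_1(b)-h_1(i,b))/2}
\Bigl( \sum_{P\subset \tau}\bigl| f_P^{(1)}\bigr|^2\Bigr)^{1/2}
\Bigl( \sum_{P'\subset \tau}\bigl| f_{P'}^{(2)}\bigr|^2\Bigr)^{1/2}.
\end{multline*}
Applying the Minkowski and Cauchy-Schwarz inequalities in $(\tau ,\omega )$ we
obtain
$$
\sum_I|\widehat\lambda_I(r)|^2\lesssim \Lambda^{(d-1)(n-i)+g_1(b)-h_1(i,b)}
S^{(1)}_{b,n,J}(r)S^{(2)}_{b,n,J}(r).
$$
Since $b\le n-1$, the integral of $\chi (rt)$ over $Z_n$ vanishes for
$|t|>\Lambda^{-b}$. Hence the functions $\widehat\lambda_I$ are orthogonal in
$L_2(Z_n)$, and the Cauchy-Schwarz inequality in $r$ completes the proof.
$\qquad \blacksquare$

\medskip
Finally, we lower the frequency in the distance energy.

\begin{lem}
If $0\le n-b\le \min (R(b)+M,J(i,n))$, then
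$$
G(i,n)\lesssim \Lambda^{g(b)-h(b,n)}G(i,b).
$$
\end{lem}

{\it Proof}. The assumption implies $2b\ge n+i+4$. For a $b$-cube $P$ and a
point $y$, restrict $\mu$ to those $x\in P$ for which $(x,y)$ is an
$(i,n)$-pair, and let $\lambda_{P,y}$ be the image under
$x\mapsto \rho (x-y)$. Then
$\lambda_{i,n}=\sum_P\int \lambda_{P,y}\,d\mu (y)$.

Suppose that $\lambda_{P,y}\ne 0$. Choose $x_P$ so that $(x_P,y)$ is an
$(i,n)$-pair, and let $\omega =\omega (x_P-y)$. Then $(P,\omega )$ passes the
tests $(b,j)$, $j\le n-b-2$. By (\ref{taylor}), for $x\in P$,
$$
|\rho (x-y)-\rho (x_P-y)-B(x-x_P,\omega )|\le \Lambda^{-2b+i+1}\le \Lambda^{-n}.
$$
Hence $\rho (P-y)$ lies in one ball $I(P,y)$ of radius $\Lambda^{-b}$, and by
(\ref{energy}) and (\ref{proj}),
$$
\mathcal E_n(\lambda_{P,y})\lesssim \Lambda^{b+g(b)-h(b,n)}\mu (P)^2.
$$

Moreover, $(x,y)$ is an $(i,b)$-pair for {\it every} $x\in P$. Indeed, this is
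true for $x_P$. The tests involved depend on $x$ only through $P$ and on the
direction only through its $(b-i-1)$-cap, and by (\ref{taylor}) this cap is the
same for all $x\in P$. Thus, for a ball $I$ of radius $\Lambda^{-b}$,
$$
\sum_P\mu (P)\,\mu \{ y:\ \lambda_{P,y}\ne 0,\ I(P,y)=I\} \le \lambda_{i,b}(I).
$$
By the Minkowski inequality,
$\mathcal E_n(\lambda_{i,n}|_I)\lesssim
\Lambda^{b+g(b)-h(b,n)}\lambda_{i,b}(I)^2$. It remains to sum over $I$ and use
(\ref{energy}). $\qquad \blacksquare$

\medskip
{\bf 4.2. Induction on scales.} Now we can estimate both energies for an
arbitrary profile.

\begin{prop}
For any $\varepsilon \in (0,1)$, there are $M$ and $C_\varepsilon$, depending
only on $d$ and $\varepsilon$, with the following property. For every $N$, all
sufficiently large $T$, and all $\mu$ and $g$,
\begin{align}
F(a,n,J)&\le \Lambda^{C_\varepsilon +\varepsilon (n-a)-2h(a,n)},
&&\text{if }2J\ge n-a;\label{Fbound}\\
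G(i,n)&\le \Lambda^{C_\varepsilon +\varepsilon (n-i-M/2)-h(i,n)-h(i+M,n)},
&&\text{if }n-i\ge M.\label{Gbound}
\end{align}
\end{prop}

{\it Proof}. We use induction on the length $L$, equal to $n-a$ or $n-i$. One
step will involve a bounded number of the relations $\lesssim$. Its loss in the
exponent of $\Lambda$ will be either $O(1)$ or $O(M)$, with constants depending
only on $d$. We choose $M$ so that $\varepsilon M/2$ exceeds the losses of the
first kind, and then $L_0\ge 100M$ so that $\varepsilon L_0/4$ exceeds those of
the second kind.

We have $S_{a,n,J}\le m_a$ and $\lambda_{i,n}(K)\le m_i$, whence
$F(a,n,J)\le \Lambda^{dL-2g(a)}$ and $G(i,n)\le \Lambda^{L-2g(i)}$. Since
$g(i)\ge g(i+M)-dM$, both assertions hold for $L<L_0$ if
$C_\varepsilon =2dL_0$. Let $L\ge L_0$, and suppose that they hold for all
smaller lengths.

\smallskip
We begin with (\ref{Gbound}). Let $b$ be the lowest point of $[i+M,n-M]$. By
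(\ref{R3}),
\begin{equation}\label{Rb}
R(b)+M\ge \min (b-i,n-b).
\end{equation}
Since $h(i,b)\ge h(i,n)$ and $h(b,n)\ge h(i+M,n)$, it is sufficient to prove
that
\begin{equation}\label{goal}
G(i,n)\le \Lambda^{C_\varepsilon +\varepsilon (L-M/2)-h(i,b)-h(b,n)}.
\end{equation}
There are three cases.

(a) Let $b-i\ge L/2+3$. By (\ref{Rb}), Lemma 7 applies. As $h(i+M,b)=g(b)$, the
induction hypothesis gives
$$
G(i,n)\lesssim \Lambda^{g(b)-h(b,n)}G(i,b)\le
\Lambda^{C_\varepsilon +\varepsilon (b-i-M/2)-h(i,b)-h(b,n)}.
$$
The gain $\varepsilon (n-b)\ge \varepsilon M$ covers the loss $O(1)$, and
(\ref{goal}) follows.

(b) Let $L/2-2M<b-i<L/2+3$. Put $n'=n-6M$. By (\ref{lower}),
$G(i,n)\le \Lambda^{6M}G(i,n')$. We have $0\le n'-b<L/2-4M$, so that, by
(\ref{Rb}), Lemma 7 applies with $n'$ in place of $n$. We conclude as in (a).
This time the loss is $O(M)$, and the gain is
$\varepsilon (n-b)\ge \varepsilon L/4$.

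(c) Let $b-i\le L/2-2M$. Let $n'$ be the largest integer in $[n-M,n]$ with
$h(b,n')=g(b)$. If $n'<n$, then $g(n'+1)<g(b)$, so that $g(n')\le g(b)+d$. In
any case $g(n')-h(n',n)\le g(b)-h(b,n)+d$. Since $n-n'\le M$, Lemma 7 applies
with $n'$ in place of $b$. Together with (\ref{lower}), it gives
\begin{equation}\label{casec}
G(i,n)\lesssim \Lambda^{g(b)-h(b,n)}\Bigl( G(i,n-M)+\sum_{n-M<l\le n'}
H(i,l)\Bigr) .
\end{equation}
For each $l$ in this sum, set $J=J(i,l)$. By (\ref{Rb}),
$$
M\le b-i\le \min (R(b)+M,\ l-b-2,\ J),\qquad 2J\ge l-b.
$$
Therefore Lemma 6 applies with $w_1=w_2=w_{i,l,J}$. As $h(b,l)=g(b)$, the
induction hypothesis (\ref{Fbound}) yields
$$
H(i,l)\lesssim \Lambda^{g(b)-h(i,b)}F(b,l,J)\le
\Lambda^{C_\varepsilon +\varepsilon (L-M)-h(i,b)-g(b)}.
$$
By (\ref{Gbound}), the last expression also bounds $G(i,n-M)$, because
$h(i,n-M)=h(i,b)$ and $h(i+M,n-M)=g(b)$. Substituting into (\ref{casec}) we
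get (\ref{goal}), with the spare $\varepsilon M/2$ covering the loss $O(1)$.

\smallskip
Let us turn to (\ref{Fbound}). We may now use (\ref{Gbound}) for all lengths
$\le L$. If there is $b\in (a,a+M)$ with $R(b)\ge M$, we put $a'=b$. In this
case the conditions (\ref{jump}) hold. The first one follows from (\ref{R1}),
and the next two are clear. For the last one, note that by (\ref{R2}),
$J_{b'}<2M$ for $a<b'<b$, while $J_{b'}\le n-b-2$ for $b'\ge b$. If there is no
such $b$, we put $a'=a$. In both cases, by Lemma 4 and (\ref{R2}),
\begin{equation}\label{clean}
F(a,n,J)\lesssim F(a',n,J),\qquad R(b')<M\ \text{ for }a'<b'<a'+M.
\end{equation}

Let $L'=n-a'$, and let $J^*$ be the resolution of $w_{a',n,J}$. If
$2J^*\le L'-2M$, then Lemma 5 and the induction hypotheses give
$$
F(a',n,J)\lesssim \Lambda^{C_\varepsilon +\varepsilon (L-M/2)-2h(a,n)},
$$
which implies (\ref{Fbound}).

Otherwise there is $b>a'$ with $J_b=J^*>L'/2-M$. Then $R(b)>L'/2-2M\ge M$, so
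that $b\ge a'+M$ by (\ref{clean}). Also $J^*\le n-b-2$, whence $b-a'<L'/2+M$.
Put $a''=a'$ if $b-a'\le L'/2-2M$, and $a''=a'+4M$ otherwise. In both cases
$$
0<b-a''\le L'/2-2M<\min (R(b),J_b),\qquad 2(b-a'')\le n-a''-3.
$$
Thus (\ref{jump}) holds with $a''$ in place of $a$, and the two parts of
Lemma 4 give
$$
F(a,n,J)\lesssim \Lambda^{2d(a''-a')}F(b,n,J).
$$
We apply the induction hypothesis to $F(b,n,J)$. If $a''=a'$, the loss is
$O(1)$, and the gain is $\varepsilon (b-a)\ge \varepsilon M$. If $a''>a'$, the
loss is $O(M)$, and the gain is at least $\varepsilon L/4$. This proves
(\ref{Fbound}). $\qquad \blacksquare$

\section{Distance Sets}

{\bf 5.1. Positive measure.} From now on, $Q$ is an arbitrary non-degenerate
quadratic form on $K^d$.

\begin{teo}
If $E\subset K^d$ is a Borel set with $\dim E>\lceil d/2\rceil$, then $D_Q(E)$
contains a compact set of positive Haar measure.
\end{teo}

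{\it Proof}. Let $k=\lceil d/2\rceil$. Take an $s$-measure on $E$ with $s>k$
and $\eta =s-d/2\le 1$. If $Q$ vanished at all differences of points of its
support, then by polarization the support would lie in a translate of a totally
isotropic subspace. The dimension of such a subspace is at most $d/2<s$. Hence
the support contains points $x_0,y_0$ with $Q(x_0-y_0)\ne 0$.

We move $y_0$ to the origin and divide $Q$ by $Q(x_0-y_0)$. Completing
$e_1=x_0-y_0$ to an orthogonal basis, whose other vectors are sufficiently
small, we bring $Q$ to the form (\ref{normal}). Let $\mu_1,\mu_2$ be the
normalized restrictions of our measure to the balls of a small radius around
$e_1$ and 0. They satisfy the assumptions of Section 2.4, in either order. Let
$\lambda$ be the image of $\mu_1\times \mu_2$ under $\rho (x-y)$. We have
$Q=\rho^2$, and near the point 1 the map $t\mapsto t^2$ multiplies all
distances by $|2|\ne 0$. Thus it suffices to prove that $\lambda$ is absolutely
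continuous.

Put $\beta =\eta /(8d)$, $\varepsilon =\eta \beta /2$, and take $M$,
$C_\varepsilon$ from Proposition 1. We fix $N$, large in terms of $d$ and
$\eta$, and let $T\to \infty$. Below, the constants $C$ do not depend on $T$.

For $\mu =\mu_1$ or $\mu_2$, discard the points $x$ for which
$\mu (P_{b+1}(x))\le \Lambda^{-d-1}\mu (P_b(x))$ for some $b<N$. Their measure
is at most $N\Lambda^{-1}$. For any other point $x$, round the numbers
$\mu (P_b(x))$ up to powers of $q$, and take the results as $m_b$. This assigns
to $x$ a profile $g$. At most $CT^N$ profiles occur, and their sets $X_N$ are
disjoint. Since $\mu$ is an $s$-measure, for large $T$ all these profiles
satisfy
\begin{equation}\label{frost}
g(b)\ge \eta b-1,\qquad 0\le b\le N.
\end{equation}

Consider a profile $g_1$ of $\mu_1$ and a profile $g_2$ of $\mu_2$. Let $b$ be
the lowest point of $[\lceil \beta N\rceil ,N]$ for $g_1$. Then
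$\eta b-1\le g_1(b)\le d\lceil \beta N\rceil$, so that $5\le b\le N/4$. Let
$J=J(0,N)$; note that $b\le J$ and $2J\ge N-b$. Take $w_2=w^{(2)}_{0,N,J}$.
Obtain $w_1$ from $w^{(1)}_{0,N,J}$ by imposing in addition all the tests
$(b,j)$, $j\le b$. Denote by $\lambda_{g_1,g_2}$ the corresponding measure of
Lemma 6, with $i=0$, $n=N$. By Lemma 6 and (\ref{Fbound}),
$$
\int\limits_{Z_N}|\widehat\lambda_{g_1,g_2}(r)|^2\,dr\lesssim
\Lambda^{g_1(b)-h_1(0,b)+C_\varepsilon +\varepsilon N-h_1(b,N)-h_2(b,N)}.
$$
Here $h_1(b,N)=g_1(b)$, while by (\ref{frost}), $h_1(0,b)\ge -1$ and
$h_2(b,N)\ge 2\varepsilon N-1$. The full exponent is thus at most
$C_\varepsilon +O(1)-\varepsilon N$. If $N$ was taken large enough,
\begin{equation}\label{decay}
\int\limits_{Z_N}|\widehat\lambda_{g_1,g_2}(r)|^2\,dr\le \Lambda^{-1}.
\end{equation}

The remainder $\lambda'=\lambda -\sum \lambda_{g_1,g_2}$ is a positive measure.
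It comes from pairs in which one of the points is discarded, or fails, together
with $\omega (x-y)$, some test for its own profile. Fix a test $(b,j)$ for the
point $x$. Call a $j$-cap $\theta$ heavy for $x$ if
$\mu_2\{ y:\ \omega (x-y)\in \theta \} >\Lambda^{1-kj}$. By Lemma 2, the pairs
whose direction lies in a heavy cap have measure $\le C\Lambda^{-\varkappa}$.
By Lemma 3, for each $x$, the points $y$ whose direction lies in a failing cap
which is not heavy have measure at most
$$
\Lambda^{dj/2-2}\Lambda^{1-kj}\le \Lambda^{-1},
$$
because $k\ge d/2$. The tests for $y$ are treated in the same way. Since the
number of tests does not depend on $T$,
\begin{equation}\label{rest}
\lambda'(K)\le C\left( \Lambda^{-\varkappa}+\Lambda^{-1}\right) .
\end{equation}

Let $\varphi_T(t)=q^{NT}\lambda (t+\varpi^{NT}O)$, $t\in O$. The difference
$\varphi_T-\varphi_{T-1}$ is obtained from $\lambda$ by restricting its Fourier
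transform to the set $q^{N(T-1)}<|r|\le q^{NT}$, which lies in $Z_N$ for
$T\ge N$. We apply this operation to each $\lambda_{g_1,g_2}$ and to $\lambda'$
separately. Using the Plancherel identity, (\ref{decay}) and (\ref{rest}) we
find that
$$
\|\varphi_T-\varphi_{T-1}\|_{L_1(O)}\le CT^{2N}q^{-T/2}+2\lambda'(K)\le
CT^{2N}q^{-T/2}+Cq^{-\varkappa T}.
$$
Hence $\varphi_T$ converges in $L_1(O)$. The measures $\varphi_T\,dt$ converge
weakly to $\lambda$, so that $\lambda$ is absolutely continuous.
$\qquad \blacksquare$

\medskip
Taking $Q(z)=z_1z_2$ and $E=Y\times Y$ we see that the set $(Y-Y)(Y-Y)$ has
positive measure for every Borel set $Y\subset K$ with $\dim Y>1/2$. A closed
subfield of index 2, if there is one, has dimension exactly $1/2$.

\bigskip
{\bf 5.2. Sharpness.} The examples below are modelled on Falconer's lattice
example \cite{F} and on the finite field example from \cite{HIKR}.

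\begin{teo}
For every $Q$, there is a compact set $E\subset K^d$ with $\dim E\ge d/2$, for
which $D_Q(E)$ has measure zero. If $d$ is odd and $Q$ has Witt index
$(d-1)/2$, there is such a set with $\dim E\ge (d+1)/2$.
\end{teo}

{\it Proof}. In positive characteristic, let $\mathcal A=\mathbb F_q[\varpi ]$,
$\pi =\varpi$, and call the elements of $\mathbb F_q$ digits. If
$[K:\mathbb Q_p]=n$, then by Krasner's lemma $O=\mathbb Z_p[\zeta ]$ for an
algebraic integer $\zeta$ of degree $n$ over $\mathbb Q$. In this case let
$\mathcal A=\mathbb Z[\zeta ]$, $\pi =p$, and call digits the combinations of
$1,\zeta ,\ldots ,\zeta^{n-1}$ with coefficients $0,\ldots ,p-1$. In both cases
$\mathcal A$ is dense in $O$, there are $\kappa =|\pi |^{-1}$ digits, and each
$x\in O$ has a unique expansion $\sum x_l\pi^l$ in digits.

Choose integers $l_1<l_2<\cdots$ with $l_\nu \ge \nu^2$ and
$l_{\nu +1}/l_\nu \to \infty$. Let $Y_0$ consist of the elements of $O$ whose
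digits vanish at all positions from the intervals $[l_\nu ,2l_\nu +\nu )$.
Define $Y_1$ similarly by the intervals $[l_\nu ,l_\nu +\nu )$. The lower
density of the free positions is $1/2$ for $Y_0$, and 1 for $Y_1$. Thus the
uniform distribution of the free digits is an $s$-measure for every $s<1/2$,
respectively for every $s<1$.

The nonzero squares form an open subgroup of $K^\times$, so that we may assume
that $Q$ is diagonal with coefficients in $\mathcal A$. Let $E=Y_0^d$. If we
truncate all expansions before the position $l_\nu$, the resulting values
$Q(x-y)$ are polynomials in $\varpi$ of degree $\le 2l_\nu +C$, or have integer
coordinates of size $\le Cp^{2l_\nu}$ in the basis $\{\zeta^m\}$. Hence
$D_Q(E)$ is covered by $C\kappa^{2l_\nu}$ balls of measure
$\kappa^{-2l_\nu -\nu}$, and it has measure zero.

In the same way, $Y_1-Y_1$ is covered by $C\kappa^{l_\nu}$ balls of measure
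$\kappa^{-l_\nu -\nu}$. If $d=2m+1$ and the Witt index is $m$, we may assume
that
$$
Q(z)=z_1z_2+\cdots +z_{2m-1}z_{2m}+cz_d^2.
$$
For $E=(O\times \{0\})^m\times Y_1$ we have $\dim E\ge m+1$, while
$D_Q(E)=\{ ct^2:\ t\in Y_1-Y_1\}$ has measure zero. $\qquad \blacksquare$

\medskip
Theorems 1 and 2 prove (\ref{main}). If $q$ is odd, a diagonal form with unit
coefficients has an anisotropic kernel of dimension $\le 2$. Therefore, for odd
$q$ and all $d\ge 2$,
$$
s(x_1^2+\cdots +x_d^2)=\lceil d/2\rceil .
$$

\bigskip
{\bf 5.3. Interior points.} The first part of the next theorem is the analog of
the theorem of Mattila and Sj\"olin \cite{MS}. The second part shows that in
Theorem 1 the positivity of measure cannot in general be replaced by the
existence of an interior point. It applies, for example, to
$K=\mathbb F_q((t))$, $K_0=\mathbb F_q((t^2))$, and the sum of an even number
of squares, if $q\equiv 1\pmod 4$.

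\begin{teo}
{\rm (i)} If $E\subset K^d$ is a Borel set with $\dim E>(d+1)/2$, then $D_Q(E)$
has an interior point.

{\rm (ii)} Suppose that $K$ is a quadratic extension of a closed subfield
$K_0$, $d$ is even, and $Q$ has Witt index $d/2$. Then there is a compact set
$E$ with $\dim E=(d+1)/2$, for which $D_Q(E)$ is nowhere dense.
\end{teo}

{\it Proof}. (i) Construct $\mu_1,\mu_2,\lambda$ as in the proof of Theorem 1,
now with $s>(d+1)/2$. We take the two balls so small that $\rho (x-y)$ is
always the square of a unit. By Lemma 1(ii), for large $|r|$,
$$
\widehat\lambda (r)=\gamma (r)^{-1}\int\limits_\Omega \widehat\mu_1(r\omega )
\overline{\widehat\mu_2(r\omega )}\,d\omega .
$$
By polar coordinates and (\ref{planch}), the integral of $|\widehat\lambda |$
over $|r|=R$ is at most $CR^{-(d-1)/2}R^{d-s}$. Thus $\widehat\lambda$ is
integrable, and $\lambda$ has a continuous density.

(ii) Let $\{t_\nu \}$ be a dense sequence in $K\setminus \{0\}$, in which every
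term is repeated infinitely often. We will construct a compact set $Y\subset O$
carrying a measure which is an $s$-measure for all $s<1$, such that
\begin{equation}\label{avoid}
(Y-Y)\cap t_\nu K_0=\{0\}\quad \text{for all }\nu
\end{equation}
(for constructions of this kind over $\mathbb R$ see \cite{Ma}).

Let $q_0$ and $\varpi_0$ be the number of residue classes and a prime element
of $K_0$. Let $\ell_\nu :\ K\to K_0$ be a $K_0$-linear map with the kernel
$t_\nu K_0$. Start with $Y^{(1)}=O$. Suppose that $Y^{(\nu )}$ is a compact
open set of measure $v_\nu$, and divide it into balls of the same radius
$\delta_\nu \le q^{-\nu}$. Label these balls by distinct words of a length
$n_\nu$ in the $q_0$ digits of $K_0$. In each ball, keep the points $x$ for
which the $\varpi_0$-adic digits of $\ell_\nu (x)$ at the positions
$m,\ldots ,m+n_\nu -1$ form the label of this ball. This defines a compact open
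set $Y^{(\nu +1)}$.

Choose a radius $r_\nu \le \delta_\nu$, smaller than the preceding ones, with
$r_\nu^{1/\nu}\le v_\nu q_0^{-n_\nu}$. Then take $m$ so large that the image
under $\ell_\nu$ of the ball $|x|\le r_\nu$ contains $\varpi_0^m(O\cap K_0)$.
With this choice, we keep exactly the proportion $q_0^{-n_\nu}$ of every ball
of radius $r_\nu$ in $Y^{(\nu )}$. Thus $v_{\nu +1}\ge r_\nu^{1/\nu}$, and the
normalized Haar measures of $Y^{(\nu )}$ and $Y^{(\nu +1)}$ agree on balls of
radii $\ge r_\nu$. They converge to a measure on $Y=\bigcap Y^{(\nu )}$, which
gives a ball of radius $r\in [r_{\nu +1},r_\nu ]$ a mass at most
$r/v_{\nu +1}\le r^{1-1/\nu}$. Two distinct points of $Y$ receive different
labels for all large $\nu$, and then $\ell_\nu$ separates them. This proves
(\ref{avoid}).

We may assume that $Q(z)=z_1z_2+\cdots +z_{d-1}z_d$. The Haar measure of
$O_0=O\cap K_0$ is a $\frac12$-measure in $K$. Hence the set
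$$
E=O_0\times Y\times (O\times \{0\})^{d/2-1}
$$
has dimension $\ge (d+1)/2$. By (\ref{avoid}), the compact set
$D_Q(E)=O_0\cdot (Y-Y)$ contains none of the points $t_\nu$, so that it is
nowhere dense. By (i), $\dim E=(d+1)/2$. $\qquad \blacksquare$

\end{document}
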